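# Schauder bases of translates in $L^p(\mathbb R)$ for every $1<p<\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L^p(\mathbb R)$ has a Schauder basis of translates of a single function for every $1<p<\infty$. Freeman, Liehr and Taylor recently proved this for $p\ge2$. The range $1<p<2$ was open, and for $p\le(1+\sqrt5)/2$ not even a Schauder frame of uniformly discrete translates was known. Our generator is nonnegative, and one system works simultaneously for all $p$ in any given compact subinterval of $(1,\infty)$. We also show that no system works for all $p>1$, and that for $p<2$ the basis constant cannot be arbitrarily close to $1$.

## 1. Introduction

Write $T_\lambda g=g(\cdot-\lambda)$. Does $L^p(\mathbb R)$ have a Schauder basis of the form $(T_{\lambda_n}g)$? The question was posed by Olson and Zalik [OZ] for $p=2$, and by Odell, Sari, Schlumprecht and Zheng [OSSZ, Problem 4.4] for $1<p<\infty$. The best previous results are as follows.

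* There is no such basis for $p=1$, and there is no unconditional one for any $p$ [OZ, OSSZ, FOSZ]. For $1\le p\le2$, Lev and Tselishchev [LT1] excluded even unconditional Schauder frames of translates.
* Freeman, Liehr and Taylor [FLT] constructed bases of translates for each $2\le p<\infty$, with entire generators. For $p=2$ their basis constant is arbitrarily close to $1$. For $p>2$ their generator is nonnegative, and the translations can be taken from any unbounded set.
* The translation set of a basis must be uniformly discrete. A weaker question in [OSSZ] asks for a Schauder frame of uniformly discrete translates, so that expansions need not be unique. Lev and Tselishchev [LT2, LT3] constructed such frames for $p>(1+\sqrt5)/2$. They report that their key lemma fails below this exponent [LT3, §3.1].

We answer both questions for every $p$.

**Theorem 1.** *Let $1<p_0\le p_1<\infty$. There are a nonnegative function $g\in L^{p_0}(\mathbb R)\cap L^{p_1}(\mathbb R)$ and real numbers $\lambda_1,\lambda_2,\dots$ such that $(T_{\lambda_n}g)$ is a Schauder basis of $L^p(\mathbb R)$ for every $p\in[p_0,p_1]$. One can also arrange that $\operatorname{dist}(\lambda_n,\mathbb Z)\to0$ and $\inf_{m\ne n}|\lambda_n-\lambda_m|\to\infty$.*

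Thus, for $1\le p<\infty$, the space $L^p(\mathbb R)$ has a basis of translates if and only if $p>1$. The main new case is $1<p<2$. The simultaneous statement and the nonnegativity at $p=2$ also go beyond [FLT], whose results we do not use.

The next theorem gives two limits on what can be achieved.

**Theorem 2.** *Let $(T_{\lambda_n}g)$ be a Schauder basis of $L^p(\mathbb R)$, $1<p<\infty$.*

*(a) There is $r_0>1$ such that $g\notin L^r(\mathbb R)$ for $1\le r\le r_0$. In particular, no system of translates is a basis of every $L^p(\mathbb R)$, $1<p\le 2$.*

*(b) If $p<2$, the basis constant is at least $K_p$, where $K_p>1$ depends only on $p$.*

**Method.** We add finite blocks of translates, changing the generator slightly at each step. There are three ingredients.

1. *Many representations of one function.* We start from a Menshov-type identity which, after a small change of the generator, approximates it by a combination of its distant translates. Such identities, and the averaging of $n$ copies with separated spectra, are used in [LT3]. There the cost of $n$ copies leads to the golden ratio. We take $k$-fold tensor products, which give $n^k$ representations at the cost of $kn$ copies.
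2. *A norm on the coefficients.* We build a dyadic norm of Besov type in which partial sums are bounded and the average of these representations has norm one. Conditional finite blocks play a related role in [FPT].
3. *A stabilizer.* We add a small function to the generator which forces the translates to have this norm and a complemented span. We first define it for abstract commuting isometries. We then move it to the line by averaging over a large box, as in Calderón's transference principle [C].

**Conventions.** We use real scalars, since a basis of real $L^p$ is also a basis of complex $L^p$. Write $p'=p/(p-1)$ and $[n]=\{1,\dots,n\}$.

Fix an integer $\kappa\ge2$ with $[p_0,p_1]\subset\mathcal P:=[\kappa',\kappa]$. Thus $1/p,\ 1/p'\ge1/\kappa$ for $p\in\mathcal P$. Let $\mathcal X=L^{\kappa'}(\mathbb R)\cap L^\kappa(\mathbb R)$, with norm $\|f\|_{\mathcal X}=\max_{p\in\mathcal P}\|f\|_p$.

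In Sections 2–6 all estimates hold for every $p\in\mathcal P$, and $C$ denotes constants depending only on $\kappa$. The functions, translations and linear maps that we construct do not depend on $p$.

## 2. Reduction to one block

Call $E\subset\mathbb R$ *thin* if, for every bounded set $B$, the integers $N$ with $(B+N)\cap E\neq\emptyset$ have density zero. Bounded sets are thin, and so are finite unions of thin sets.

**Proposition 3.** *Let $g,h\in\mathcal X$ with $g\ge0$ and $\|g-1_{[0,1]}\|_{\mathcal X}<1/2$. Let $E$ be thin and let $\varepsilon>0$. Then there exist*

* *a function $g'\ge0$ with $\|g'-g\|_{\mathcal X}<\varepsilon$;*
* *a finite ordered set $J$, and reals $(\lambda_x)_{x\in J}$ lying within $\varepsilon$ of distinct nonzero multiples of an integer $N>1/\varepsilon$;*
* *linear maps $\phi:\mathbb R^J\to\mathbb R$ and $\Psi:\mathbb R^J\to\mathcal X$, and a bounded measurable set $D$ disjoint from $E$,*

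*such that the following hold, with $\|u\|_*=|\phi(u)|+\|\Psi u\|_p$.*

*(a) The map $(\phi,\Psi)$ is a bijection of $\mathbb R^J$ onto $\mathbb R\times\operatorname{ran}\Psi$. Also $\|u\|_1\le C'\|u\|_*$, where $C'\ge1$ may depend on all the data but not on $p$.*

*(b) $\|1_{J'}u\|_*\le C\|u\|_*$ for every initial segment $J'$ of $J$.*

*(c) There is a projection $Q$ of $L^p$ onto $\operatorname{ran}\Psi$ with $\|Q\|\le C$ and $Q=1_DQ1_D$.*

*(d) $\big\|\sum_x u_xT_{\lambda_x}g'-\phi(u)h-\Psi u\big\|_p\le\varepsilon\|u\|_*$.*

**Proof of Theorem 1 from Proposition 3.** Enumerate the Walsh functions of all the intervals $[m,m+1)$, $m\in\mathbb Z$, as $e_1,e_2,\dots$, keeping the Paley order on each interval. By Paley's theorem [Pa] and interpolation, $(e_r)$ is a normalized basis of $L^p(\mathbb R)$ with constant at most $C$.

*Induction.* Start with $g_0=1_{[0,1]}$. At stage $r$ we apply Proposition 3 to $g_{r-1},h_r,E_r,\varepsilon_r$, specified below, and obtain $g_r,J_r,\lambda_{r,x},\phi_r,\Psi_r,D_r,Q_r,C'_r$.

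We then choose integers $b_{r,0}=0$ and $b_{r,i}\ge2^i$ $(i\ge1)$ so that the sets $D_r+b_{r,i}$, $i\geq 0$, are disjoint from one another and from $E_r$. This is possible because $E_r$ is thin. The union of these sets is again thin.

The set $E_r$ is the union of the supports of $e_1,\dots,e_r$ and of all $D_s+b_{s,i}$ with $s<r$. The target function is
$$h_r=e_r+\sum_{s<r}\sum_{i\ge0}(T_{b_{s,i+1}}-T_{b_{s,i}})Q_sT_{-b_{s,i}}e_r .$$
This sum is finite, so $h_r\in\mathcal X$. We take $\varepsilon_1<1/4$ sufficiently small and $\varepsilon_{r+1}\le\varepsilon_r/(2C_r')$. We also take $1/\varepsilon_{r+1}$ larger than twice the modulus of every translation already chosen. This gives the stated properties of the translation set.

The $g_r$ converge in $\mathcal X$ to some $g\ge0$, and $\|g-g_r\|_{\mathcal X}\le\varepsilon_r/C'_r$. By (a) and (d),
$$\Big\|\sum_{x\in J_r}u_xT_{\lambda_{r,x}}g-\phi_r(u)h_r-\Psi_ru\Big\|_p\le2\varepsilon_r\big(|\phi_r(u)|+\|\Psi_ru\|_p\big).\tag{2.1}$$

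*An isomorphism.* We use a form of Pełczyński's decomposition method [Pe]. The spaces $\mathcal N_{r,i}=T_{b_{r,i}}\operatorname{ran}\Psi_r$ are disjointly supported. By (c),
$$\Pi=\sum_{r,i}T_{b_{r,i}}Q_rT_{-b_{r,i}}$$
is a projection of norm at most $C$ onto their $\ell^p$-sum. Let $\Sigma$ be the isometry of this sum into itself that translates each $\mathcal N_{r,i}$ onto $\mathcal N_{r,i+1}$. Let $\mathcal N$ be the $\ell^p$-sum of the $\mathcal N_{r,0}$. Then
$$\mathcal V:L^p\oplus\mathcal N\to L^p,\qquad \mathcal V(f,f')=(f-\Pi f)+\Sigma\Pi f+f'$$
is a bijection with $\|\mathcal V\|,\|\mathcal V^{-1}\|\le C$. The support of $e_r$ misses $D_s+b_{s,i}$ for $s\ge r$, so $\mathcal V(e_r,0)=h_r$.

*The basis.* The spaces $\mathbb Re_r\oplus\mathcal N_{r,0}$ form a Schauder decomposition of $L^p\oplus\mathcal N$ with constant at most $C$. By (a) and (b), the vectors
$$\zeta_{r,x}=(\phi_r(\delta_x)e_r,\ \Psi_r\delta_x),\qquad x\in J_r,$$
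form a basis of the $r$-th space with constant at most $C$. Listed block by block, they therefore form a basis of $L^p\oplus\mathcal N$.

By (2.1), the map $\zeta_{r,x}\mapsto T_{\lambda_{r,x}}g$ extends to an operator whose distance from $\mathcal V$ is at most $C\sum_r\varepsilon_r\le2C\varepsilon_1$. For small $\varepsilon_1$ this operator is an isomorphism onto $L^p$, for all $p\in\mathcal P$. Hence the translates form a basis. ∎

## 3. A discrete model

In Sections 3–5 we fix the following data:

* a power of two $\ell\ge2$ and a number $c>0$;
* functions $g_i,g_i^*$, indexed by $i\in\mathbb Z_\ell=\mathbb Z/\ell\mathbb Z$, with $\|g_i\|_{\mathcal X},\|g_i^*\|_{\mathcal X}\le2$ and $\int g_ig_i^*=1$.

Put
$$h_0=\frac c\ell\sum_{i\in\mathbb Z_\ell}(-1)^ig_i .$$
Let $n$ be a large power of two. We write $o(1)$ for quantities tending to zero as $n\to\infty$ with these data fixed, uniformly in $p$. The constants $C$ do not depend on the data or on $n$. Set
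$$k=18\kappa^3,\qquad \beta=\frac1{4k},\qquad M=n^{3\kappa},\qquad R=n^{6\kappa^2},\qquad P=\frac{n^k}{\ell}.$$
Note that $n^{k/\kappa}=R^3$ and $3\beta\le1/\kappa$.

### The basic identity

On $\mathbb Z$ define
$$\nu=\frac1M\sum_{r=1}^M\delta_{2r-1},\qquad\mu=\delta_0+\nu,\qquad b(j)=(-1)^j\Big(1-\frac{|j|}{R+1}\Big)_+,\qquad a=\delta_0-b .$$
The support of $a$ is $\Lambda=\{j:1\le|j|\le R\}$. We have $\mu\geq 0$, $\mu(0)=1$, $\|\mu\|_1=2$, and $\|\nu\|_p,\|\nu\|_{p'}\le n^{-3}$.

Since $\nu$ is a probability measure on odd integers in $[1,2M]$, we have $|\mu*b|\le2M/R$. The support of $\mu*b$ has at most $5R$ points, so
$$\|\mu*b\|_p\le10MR^{-1/\kappa}\le10n^{-3}.$$
Hence $\|\mu*a-\delta_0\|_p\le11n^{-3}$. The inequality $\|\bigotimes_r f_r-\delta_0\|_p\le\prod_r(1+\|f_r-\delta_0\|_p)-1$ now gives:

**(3.1)** *A tensor product of at most $kn$ factors, each equal to $\mu$ or $\mu*a$, is within $Cn^{-2}$ of $\delta_0$ in $\ell^p$.*

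### The block

Let $G=(\mathbb Z^n)^k$ and $\mu_G=\mu^{\otimes kn}$. Let $\mathbf e_1,\dots,\mathbf e_n$ be the unit vectors of $\mathbb Z^n$. The points
$$\gamma(\sigma,j)=(j_1\mathbf e_{\sigma_1},\dots,j_k\mathbf e_{\sigma_k}),\qquad\sigma\in[n]^k,\quad j\in(\mathbb Z\setminus\{0\})^k,$$
are distinct and nonzero. Fix a bijection $(s,i)\mapsto\sigma(s,i)$ from $[P]\times\mathbb Z_\ell$ onto $[n]^k$. Put
$$\Omega=[P]\times\Lambda^k,\qquad J=\Omega\times\mathbb Z_\ell .$$
Order both sets lexicographically, using the natural order on each factor and $0<1<\dots<\ell-1$ on $\mathbb Z_\ell$.

For $x=(s,j,i)\in J$ let $\gamma_x=\gamma(\sigma(s,i),j)$. For $u\in\mathbb R^J$ let $u_{s,i}=u(s,\cdot,i)$, extended by zero to $\mathbb Z^k$. Define $A,A_0:\ell^p(J)\to\ell^p(G;L^p)$ by
$$(Au)(\gamma)=\sum_{x=(s,j,i)}u_x\,\mu_G(\gamma-\gamma_x)\,g_i,$$
$$(A_0u)\big(\gamma(\sigma(s,i),j)\big)=(\mu^{\otimes k}*u_{s,i})(j)\,g_i\qquad\big(j\in(\mathbb Z\setminus\{0\})^k\big),$$
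with $A_0u=0$ at all other points of $G$. In particular $(A_0u)(0)=0$.

Finally, define $\alpha_s,\alpha\in\mathbb R^J$ by
$$\alpha_s(s',j,i)=\frac c\ell\,1_{\{s'=s\}}(-1)^ia^{\otimes k}(j),\qquad\alpha=\frac1P\sum_{s\in[P]}\alpha_s .$$

**Lemma 4.**

*(i) $\|Au\|\le C\sum_{s,i}\|\mu^{\otimes k}*u_{s,i}\|_p$.*

*(ii) $\max_s\|A\alpha_s-\delta_0\otimes h_0\|=o(1)$.*

*(iii) $\|A_0\|\le C$ and $\|A-A_0\|=o(1)$.*

*Proof.* List first the $k$ coordinates of $G$ selected by $\sigma(s,i)$. The contribution of $u_{s,i}$ to $Au$ is then
$$(\mu^{\otimes k}*u_{s,i})\otimes\mu^{\otimes(kn-k)}\otimes g_i .$$
So (i) and (ii) follow from (3.1).

For (iii), let $H:\ell^p([n]\times\Lambda)\to\ell^p(\mathbb Z^n)$ send $\delta_{(r,j)}$ to the translate of $\mu^{\otimes n}$ by $j\mathbf e_r$. Obtain $H_0$ by keeping, in this column, only the entries on $(\mathbb Z\setminus\{0\})\mathbf e_r$. These punctured axes are disjoint, so $\|H_0\|\le2$.

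If $f\in\ell^p(\Lambda)$ is placed on the $r$-th axis, then
$$(H-H_0)f=(\mu*f)\otimes(\mu^{\otimes(n-1)}-\delta_0)+(\nu*f)(0)\,\delta_0 .$$
By (3.1) and $\|\nu\|_{p'}\le n^{-3}$, this has norm at most $Cn^{-2}\|f\|_p$. Summing over $r$ gives $\|H-H_0\|\le C/n$. By Fubini's theorem, the norm of a tensor product of operators between $\ell^p$ spaces is at most the product of their norms. Hence $\|H_0^{\otimes k}\|\le 2^k$ and $\|H^{\otimes k}-H_0^{\otimes k}\|\le C/n$.

The operators $A$ and $A_0$ are obtained from $H^{\otimes k}$ and $H_0^{\otimes k}$ by multiplying each column by the corresponding $g_i$. Both $H_0^{\otimes k}$ and $H^{\otimes k}-H_0^{\otimes k}$ have nonnegative entries. The triangle inequality in $L^p$ therefore gives (iii). ∎

## 4. A norm on the coefficients

For $\omega=(s,j)\in\Omega$ put
$$m_\omega=|a^{\otimes k}(j)|>0,\qquad\chi_{\omega,i}=(-1)^i\operatorname{sign}a^{\otimes k}(j).$$
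We regard functions on $\Omega$ also as functions on $J$ that do not depend on $i$; their own $\ell^p$ norms are taken over $\Omega$. Thus $\alpha=cn^{-k}\chi m$. To $u\in\mathbb R^J$ we associate
$$\bar u_\omega=\frac1\ell\sum_iu_{\omega,i},\qquad v_\omega=\frac1\ell\sum_i\chi_{\omega,i}u_{\omega,i},\qquad w=u-\chi v .$$
Since $\ell$ is even, $\bar w=\bar u$. The map $u\mapsto w$ is a projection of norm at most $2$ on $\ell^p(J)$.

### A weighted Haar system

Write $|\Omega|=P(2R)^k=2^T$. For $0\le t\le T$, let $\mathcal D_t$ be the partition of $\Omega$ into consecutive intervals of length $2^t$. Let $\langle f\rangle_I$ denote the average of $f$ over $I$, and put $m_I=\langle m\rangle_I$. Then
$$m_\Omega=2^{-k},\qquad \max_Im\le2^km_I\quad(I\in\mathcal D_t).\tag{4.1}$$
Indeed, $I$ is a product of dyadic intervals in the factors of $\Omega$. The mean of $|a|$ on $\Lambda$ is $1/2$, and on any proper dyadic interval of $\Lambda$ the values of $|a|$ form a positive arithmetic progression. So in each factor the maximum is at most twice the mean.

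For $I\in\mathcal D_t$, $t\ge1$, with halves $I^-$ and $I^+$, put
$$\pi_I=\frac{m_{I^-}}{2m_I}\in(0,1),\qquad d_I(v)=(1-\pi_I)\langle v\rangle_{I^-}-\pi_I\langle v\rangle_{I^+},\qquad\eta_I=\frac{m1_{I^-}}{m_{I^-}}-\frac{m1_{I^+}}{m_{I^+}} .$$
The function $\eta_I$ has mean zero, and $|\eta_I|\le2^k$. Direct computation gives
$$\frac{\langle v\rangle_{I^-}}{m_{I^-}}m1_{I^-}+\frac{\langle v\rangle_{I^+}}{m_{I^+}}m1_{I^+}-\frac{\langle v\rangle_I}{m_I}m1_I=d_I(v)\eta_I .$$
Summing over $I$, we obtain
$$v=2^k\langle v\rangle_\Omega\,m+\sum_{t=1}^T\Delta_t,\qquad\Delta_t=\sum_{I\in\mathcal D_t}d_I(v)\eta_I .\tag{4.2}$$
By counting dimensions, $m$ and the $\eta_I$ form a basis of $\mathbb R^\Omega$, and (4.2) is the expansion in this basis. Write $|d|_t=(\sum_{I\in\mathcal D_t}|d_I(v)|^p)^{1/p}$.

### The weights and the norm

Put $L=(2n)^k/c$ and, for $0\le t\le T$,
$$\rho_t=\max(1,\ell2^{-\beta t}),\qquad y_t=2^{(1-\beta)t},\qquad z_t=\min\big(y_t,\ L2^{-2\beta(T-t)}\big),$$
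$$V_t=\rho_t^{1/p}y_t,\qquad W_t=\rho_t^{1/p}z_t .$$
For large $n$ we have $R^k\le2^T\le R^{2k}$. Hence, for large $n$,
$$L2^{-2\beta T}\ge L/R\ge1,\qquad y_T\ge L,\qquad\rho_T=1.\tag{4.3}$$
It follows that $V_0=W_0=\ell^{1/p}$, $W_T=L$ and $W_t\le V_t$. Using $3\beta\le1/\kappa$, we also get
$$2^{\beta}\le\frac{W_{t+1}}{W_t}\le2^{1-\beta},\qquad2^{1/p+\beta}\le\frac{V_{t+1}}{V_t}\le2^{1-\beta}.\tag{4.4}$$

Define $\phi(u)=L\langle v\rangle_\Omega$ and
$$[u]=\|w\|_p+\Big(\sum_{t=0}^TV_t^p\sum_{I\in\mathcal D_t}|\langle\bar u\rangle_I|^p\Big)^{1/p}+\Big(\sum_{t=1}^TW_t^p|d|_t^p\Big)^{1/p},$$
$$\|u\|_B=|\phi(u)|+[u].$$
By (4.2),
$$u=\phi(u)\alpha+\sum_{t=1}^T\chi\Delta_t+w.\tag{4.5}$$
The seminorm $[\,\cdot\,]$ has kernel $\mathbb R\alpha$, and $\phi(\alpha)=1$. So $\|\cdot\|_B$ is a norm.

Below, "Young's inequality" refers to the fact that the matrix $(2^{-\beta|t-t'|})$ has norm at most $C$ on $\ell^p$.

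**Lemma 5.** *For every initial segment $J'$ of $J$, we have $\|1_{J'}u\|_B\le C\|u\|_B$.*

*Proof.* Assume $\|u\|_B=1$. Let $u'=1_{J'}u$, with associated functions $\bar u',v',w'$. Suppose that $J'$ ends in the fibre $\{\omega\}\times\mathbb Z_\ell$. Let $I_t\in\mathcal D_t$ contain $\omega$, and put $K_t=I_{t+1}\setminus I_t\in\mathcal D_t$ for $t<T$.

Each term of $[u']$ belonging to a fibre or interval that does not contain $\omega$ is either zero or equal to the corresponding term of $[u]$. So it remains to estimate the terms belonging to $\omega$ and to the $I_t$.

Averaging (4.2) over $I=I_t$ or $I=K_t$ gives
$$|\langle v\rangle_I|\le2^k\Big(|\langle v\rangle_\Omega|+\sum_{t'>t}|d_{I_{t'}}(v)|\Big).$$
We have $W_t\le2^{-\beta(t'-t)}W_{t'}$ for $t'\ge t$, and $W_T|\langle v\rangle_\Omega|=|\phi(u)|$. Young's inequality therefore yields
$$W_0|v_\omega|\le C,\qquad\sum_{t<T}W_t^p|\langle v\rangle_{K_t}|^p\le C.\tag{4.6}$$
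Consequently
$$\|u'(\omega,\cdot)\|_p\le\|u(\omega,\cdot)\|_p\le\|w\|_p+\ell^{1/p}|v_\omega|\le C.$$
This bounds $\|w'\|_p$, $W_0|v'_\omega|$ and $V_0|\bar u'_\omega|$ by $C$.

Next, $I_t=\{\omega\}\cup K_0\cup\dots\cup K_{t-1}$, so
$$|\langle v'\rangle_{I_t}|\le2^{-t}|v'_\omega|+\sum_{t'<t}2^{t'-t}|\langle v\rangle_{K_{t'}}| .$$
By (4.4), $2^{t'-t}W_t\le2^{-\beta(t-t')}W_{t'}$ for $t'\le t$. Young's inequality and (4.6) give $\sum_tW_t^p|\langle v'\rangle_{I_t}|^p\le C$. The term $t=T$ bounds $|\phi(u')|$.

The same argument with $\bar u$ and $V_t$ gives $\sum_tV_t^p|\langle\bar u'\rangle_{I_t}|^p\le C$. Here the required bound for the averages over the $K_t$ is part of the definition of $[u]$.

Finally, $|d_{I_t}(v')|\le|\langle v'\rangle_{I_{t-1}}|+|\langle v\rangle_{K_{t-1}}|$ and $W_t\le2W_{t-1}$. This bounds the remaining terms. ∎

Call $t\in\{1,\dots,T\}$ *low* if $z_t=y_t$, and *high* otherwise. For every $t$,
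$$\|\chi\Delta_t\|_p\le2^k(\ell2^t)^{1/p}|d|_t\le2^k2^{-\beta t}V_t|d|_t.\tag{4.7}$$
For low $t$ we have $V_t=W_t$. Hence
$$u^{\rm lo}:=w+\sum_{t\text{ low}}\chi\Delta_t\qquad\text{satisfies}\qquad\|u^{\rm lo}\|_p\le C[u].\tag{4.8}$$

**Lemma 6.** $\ \|Au-\phi(u)\,\delta_0\otimes h_0-A_0u^{\rm lo}\|\le o(1)\,\|u\|_B$.

*Proof.* By (4.5), (4.8) and Lemma 4(ii),(iii), it suffices to prove
$$\sum_{t\text{ high}}\|A(\chi\Delta_t)\|\le o(1)[u].$$
For high $t$ we have $W_t\ge L2^{-2\beta(T-t)}\ge L/R$.

*Case 1: $2^t\le(2R)^k$.* Choose $r\in[k]$ with $(2R)^{k-r}<2^t\le(2R)^{k-r+1}$. Membership in a half of an interval $I\in\mathcal D_t$ depends only on $(s,j_1,\dots,j_r)$, and at most $2R$ such tuples occur in $I$. Hence
$$(\chi\Delta_t)(s,j,i)=(-1)^iF(s,j_1,\dots,j_r)\,a(j_{r+1})\cdots a(j_k)$$
for some function $F$. Since $|\eta_I|\le2^k$ and $\max|a|\ge1/2$, we have $|F|\le4^k|d_I(v)|$ on the tuples occurring in $I$. So $\|F\|_p\le CR|d|_t$.

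Now use Lemma 4(i), the bounds $\|\mu\|_1=2$ and $\|\mu*a\|_p\le2$, and Hölder's inequality:
$$\|A(\chi\Delta_t)\|\le C\ell\sum_s\|F(s,\cdot)\|_p\le C\ell P^{1/p'}R\,|d|_t .$$
Since $P^{1/p'}\le n^{k-k/\kappa}=n^kR^{-3}$, the right side is at most $C\ell cR^{-1}W_t|d|_t$. There are at most $2k\log_2R$ values of $t$, so their total contribution is $o(1)[u]$.

*Case 2: $2^t>(2R)^k$.* Each half of $I\in\mathcal D_t$ is a union of sets $\{s\}\times\Lambda^k$, and
$$\chi\eta_I=\frac LP\sum_s\pm\alpha_s .$$
The sum has $P2^{t-T}$ terms, half with each sign. By Lemma 4(ii), $\|A(\chi\eta_I)\|\le o(1)L2^{t-T}$. Hölder's inequality over the $2^{T-t}$ intervals gives
$$\|A(\chi\Delta_t)\|\le o(1)\,L2^{-(T-t)/p}|d|_t\le o(1)\,2^{-\beta(T-t)}W_t|d|_t,$$
because $1/p\ge3\beta$. Summing over $t$ finishes the proof. ∎

## 5. The stabilizer

We now construct a small vector whose orbit under commuting isometries, together with $A_0u^{\rm lo}$, determines $u$ stably modulo $\alpha$.

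Give $\mathbb K=\mathbb R\times\mathbb C$ its Euclidean norm, and write $\mathbf i=\sqrt{-1}$. Call a $\mathbb K$-valued function $f=(f',f'')$ *positive* if $f'\ge|f''|$ everywhere.

Let $\Gamma$ be the disjoint union of the groups
$$\Gamma_0=\mathbb Z\times\mathbb Z^k\times\mathbb Z_\ell,\qquad\Gamma_t=\mathbb Z\quad(1\le t\le T).$$
Points of $\Gamma_0$ have mass $1$, and points of $\Gamma_t$, $t\geq 1$, have mass $\rho_t$. Let $Y=L^p(\Gamma;\mathbb K)$, regarded as a real space. We have $J\subset\Gamma_0$. For $t\ge1$ we number the intervals of $\mathcal D_t$, and so regard $\mathcal D_t$ as a subset of $\Gamma_t$.

For $x=(\omega,i)\in J$ define $U_x:Y\to Y$ as follows.

* On $\Gamma_0$, it is translation by $x$.
* On $\Gamma_t$, $t\geq 1$, let $I\in\mathcal D_t$ contain $\omega$. Put $\xi=1-\pi_I$ if $\omega\in I^-$, and $\xi=-\pi_I$ if $\omega\in I^+$. Then $U_x$ translates by the number of $I$, and multiplies the complex component by the unimodular constant $\chi_x\xi+\mathbf i\sqrt{1-\xi^2}$.

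The $U_x$ are commuting invertible isometries. They and their inverses preserve positivity and finiteness of support.

Put $\nu_k=\mu^{\otimes k}-\delta_0\ge0$. Define a positive, finitely supported $f_0\in Y$ by
$$f_0|_{\Gamma_0}=\Big(\delta_0\otimes\nu_k\otimes\big(\delta_0+\tfrac2\ell1_{\rm odd}\big),\ 0\Big),\qquad f_0|_{\Gamma_t}=\frac{(y_t,z_t)}{\ell2^t}\,\delta_0 .$$
By (3.1) and $\rho_t\le\ell$,
$$\|f_0\|_Y\le o(1)+C\ell^{-1/\kappa}.\tag{5.1}$$

Let $Su=\sum_xu_xU_xf_0$. Since $\frac2\ell1_{\rm odd}(i)=\frac1\ell(1-(-1)^i)$, we have
$$Su=\big(\nu_k*(w+\bar u),\,0\big)\quad\text{on }\Gamma_0,\tag{5.2}$$
where the convolution is in the variable $j$. At $I\in\mathcal D_t$, $t\ge1$, we have
$$(Su)'(I)=y_t\langle\bar u\rangle_I,\qquad\operatorname{Re}(Su)''(I)=\tfrac12z_td_I(v),\tag{5.3}$$
$$|\operatorname{Im}(Su)''(I)|\le\tfrac12z_t\big(|\langle\bar u\rangle_{I^-}|+|\langle\bar u\rangle_{I^+}|\big).$$
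The function $Su$ vanishes on $\Gamma_t\setminus\mathcal D_t$. Since $\|\nu_k\|_1\le2^k$ and $W_t\le V_t\le2V_{t-1}$, it follows that
$$\|Su\|_Y\le C[u].\tag{5.4}$$

**Lemma 7.** *There is a linear map $\mathcal L:\ell^p(G;L^p)\times Y\to\mathbb R^J$ such that*
$$[\mathcal L(F,f)]\le C(\|F\|+\|f\|),\qquad\mathcal L(A_0u^{\rm lo},Su)=u-\phi(u)\alpha .$$

*Proof.* We define $\mathcal L$ by three linear steps. For the estimates, assume $\|F\|+\|f\|\le1$. Call the data *exact* if $(F,f)=(A_0u^{\rm lo},Su)$.

*Step 1: the Haar coefficients.* For $I\in\mathcal D_t$, $t\geq 1$, put
$$\hat d_I=2z_t^{-1}\operatorname{Re}f''(I),\qquad \hat\Delta_t=\sum_{I\in\mathcal D_t}\hat d_I\eta_I .$$
Then $\sum_tW_t^p\sum_{I\in\mathcal D_t}|\hat d_I|^p\le2^p$. By (4.7), the vector $u^\flat=\sum_{t\text{ low}}\chi\hat\Delta_t$ satisfies $\|u^\flat\|_p\le C$. For exact data, (5.3) gives $\hat\Delta_t=\Delta_t$, and so $F-A_0u^\flat=A_0w$.

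*Step 2: the component $w$.* On $\Gamma_0$, let $\bar f'$ be the average of $f'$ over $i$. For $x=(s,j,i)\in J$ put
$$w^{(1)}_x=\int_{\mathbb R}(F-A_0u^\flat)(\gamma_x)\,g_i^*\ -\ \big(f'-\tfrac12\bar f'\big)(x).$$
The $\gamma_x$ are distinct, so $\|w^{(1)}\|_p\le C$. For exact data, (5.2) gives $f'-\frac12\bar f'=\nu_k*w$. In that case $w^{(1)}=\mu^{\otimes k}*w-\nu_k*w=w$ on $J$.

Let $w^{(2)}$ be the image of $w^{(1)}$ under the projection $u\mapsto w$. Again $\|w^{(2)}\|_p\le C$, and $w^{(2)}=w$ for exact data.

*Step 3: the averages of $w$.* Let $\mathbb E_t$ be the operator of averaging over the intervals of $\mathcal D_t$, and set $\mathbb E_{T+1}=0$. Put $q_t=y_t^{-1}\sum_{I\in\mathcal D_t}f'(I)1_I$ for $t\ge1$, and
$$w^{(3)}=w^{(2)}-\mathbb E_1\bar w^{(2)}+\sum_{t=1}^T(q_t-\mathbb E_{t+1}q_t).$$
For exact data $q_t=\mathbb E_t\bar w$, so the sum telescopes and $w^{(3)}=w$.

For general data, let $\widetilde V_t=2^{-t/p}V_t$. Then $\widetilde V_{t+1}\ge2^\beta\widetilde V_t$ and $\sum_{t\geq 1}\widetilde V_t^p\|q_t\|_p^p\le1$. For $t\ge1$,
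$$\mathbb E_t\bar w^{(3)}=\sum_{t'\ge t}(q_{t'}-\mathbb E_{t'+1}q_{t'}).$$
Young's inequality gives
$$\sum_{t\ge1}V_t^p\sum_{I\in\mathcal D_t}|\langle\bar w^{(3)}\rangle_I|^p=\sum_{t\ge1}\widetilde V_t^p\|\mathbb E_t\bar w^{(3)}\|_p^p\le C .$$
The term $t=0$ and the $\ell^p$ norm are controlled by
$$V_0\|\bar w^{(3)}\|_p\le\|w^{(3)}\|_p\le2\|w^{(2)}\|_p+\ell^{1/p}\|\mathbb E_1\bar w^{(3)}\|_p\le C.$$

Now set $\mathcal L(F,f)=\chi\sum_t\hat\Delta_t+w^{(3)}$. Since $w^{(3)}-w^{(2)}$ does not depend on $i$, the components $v$ and $w$ of this vector are $\sum_t\hat\Delta_t$ and $w^{(3)}$. So its seminorm is at most $C$. For exact data it equals $u-\phi(u)\alpha$, by (4.5). ∎

## 6. Transfer to the real line

**Lemma 8.** *Let $(\lambda_x)_{x\in J}$ be linearly independent over $\mathbb Q$, and let $\delta>0$. There are a bounded measurable set $D'$ and linear maps $\mathcal I:Y\to L^p$, $\mathcal J:L^p\to Y$ of norm at most $C$ such that*
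$$\mathcal I=1_{D'}\math\mathcal I,\qquad\mathcal J=\mathcal J1_{D'},\qquad\mathcal J\mathcal IS=S .$$
*The function $\psi=\mathcal If_0$ is nonnegative, and $\|T_{\lambda_x}\psi-\mathcal IU_xf_0\|_p\le\delta$ for all $x\in J$. The whole construction may be translated by any real number.*

*Proof.* Let $Z=\{0,\dots,K-1\}^J$, with $K$ large. For $z\in\mathbb Z^J$ write $U^z=\prod_xU_x^{z_x}$ and $z\cdot\lambda=\sum_xz_x\lambda_x$. Let $\Gamma'\subset\Gamma$ be a finite set containing the supports of all $U^{-z}f_0$ and $U^{-z}U_xf_0$, where $z\in Z$ and $x\in J$.

The numbers $z\cdot\lambda$ are distinct. So there is a bounded set $B$, of any prescribed measure, whose translates $B+z\cdot\lambda$, $z\in Z$, are disjoint: take finitely many sufficiently short intervals, sufficiently far apart. Choose $B$ so that it splits into sets $B_{\gamma,r}$, where $\gamma\in\Gamma'$ and $r\in[4]$, of measure $\operatorname{mass}(\gamma)/|Z|$.

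For $f\in Y$, let $\Theta f$ vanish outside $B$ and take on $B_{\gamma,1},\dots,B_{\gamma,4}$ the four values
$$f'(\gamma)\pm\operatorname{Re}f''(\gamma),\qquad f'(\gamma)\pm\operatorname{Im}f''(\gamma).$$
Then $\|\Theta\|\le C|Z|^{-1/p}$, and $\Theta$ maps positive functions to nonnegative ones. Averaging over the sets $B_{\gamma,r}$ and taking half-sums and half-differences gives a linear map $\Theta':L^p\to Y$ with
$$\Theta'\Theta f=1_{\Gamma'}f,\qquad\|\Theta'F\|\le C|Z|^{1/p}\|1_BF\|_p .$$

Put $D'=\bigcup_{z\in Z}(B+z\cdot\lambda)$ and
$$\mathcal If=\sum_{z\in Z}T_{z\cdot\lambda}\Theta U^{-z}f,\qquad\mathcal JF=\frac1{|Z|}\sum_{z\in Z}U^z\Theta'T_{-z\cdot\lambda}F .$$
Disjointness of supports and Hölder's inequality give $\|\mathcal I\|,\|\mathcal J\|\le C$. The choice of $\Gamma'$ gives $\mathcal J\mathcal IU_xf_0=U_xf_0$. Since all $U^{-z}f_0$ are positive, $\psi\ge0$.

Finally,
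$$T_{\lambda_x}\psi=\sum_{z\in Z+\delta_x}T_{z\cdot\lambda}\Theta U^{-z}U_xf_0 .$$
This differs from $\mathcal IU_xf_0$ by two sums, each with $|Z|/K$ disjointly supported terms. The difference has norm at most $CK^{-1/p}\|f_0\|_Y$, which is below $\delta$ for large $K$. The set $B$ may be replaced by any of its translates. ∎

**Lemma 9.** *Let $g,h\in\mathcal X$ with $g\ge0$, and let $\delta>0$. There is a compactly supported $\tilde g\ge0$ with $\|\tilde g-g\|_{\mathcal X}<\delta$ and the following property. For every sufficiently large power of two $\ell$ there are $c>0$ and $\tau_i\in(-\delta,\delta)$ such that*
$$\Big\|h-\frac c\ell\sum_{i\in\mathbb Z_\ell}(-1)^iT_{\tau_i}\tilde g\Big\|_{\mathcal X}<\delta .$$

*Proof.* Approximate $g$ by a function $g^\circ$ which is the convolution of a Gaussian with a nonzero, nonnegative, bounded function of compact support. We claim that the differences $T_\tau g^\circ-T_{\tau'}g^\circ$, with $|\tau|,|\tau'|<\delta$, span a dense subspace of $\mathcal X$.

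Suppose that $f\in\mathcal X^*=L^\kappa+L^{\kappa'}$ annihilates them. The function $\tau\mapsto\int f\,T_\tau g^\circ$ is real analytic, is constant near $0$, and tends to zero at infinity. Hence it vanishes identically.

The Fourier transform of the Schwartz function $g^\circ$ is a nonzero entire function. So the distribution $\hat f$ has discrete support. If $\hat\varphi\in C_c^\infty$, then $f*\varphi$ is an exponential polynomial with real frequencies that tends to zero at infinity, and is therefore zero. Thus $f=0$, which proves the claim.

Approximate $h$ by a combination of such differences with positive rational coefficients. By repeating terms, write it as a positive constant times a sum of differences. Add zero differences until there are $\ell/2$ of them. Finally, cut $g^\circ$ off outside a sufficiently large interval. The cutoff does not depend on how many zero differences were added. ∎

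**Proof of Proposition 3.**

*Choice of the model.* Apply Lemma 9 with $\delta<\varepsilon/4$ so small that $\|\tilde g-1_{[0,1]}\|_{\mathcal X}<1/2$. Then $\int_0^1\tilde g>1/2$. So the functions
$$g_i=T_{\tau_i}\tilde g,\qquad g_i^*=\Big(\int_0^1\tilde g\Big)^{-1}T_{\tau_i}1_{[0,1]}$$
are admissible data for Section 3, and $\|h-h_0\|_{\mathcal X}<\varepsilon/4$.

Choose first $\ell$, and then $n$, so large that:

* the function $\psi$ of Lemma 8 will satisfy $\|\psi\|_{\mathcal X}<\varepsilon/4$, which is possible by (5.1);
* $\|\mu_G-\delta_0\|_p<\varepsilon/8$;
* the factor $o(1)$ in Lemma 6 is below $\varepsilon/4$.

The norm $\|u\|_B$ is jointly continuous in $u$ and $p$. By compactness, $\|u\|_1\le C''\|u\|_B$ for some $C''$ independent of $p$.

*Placing the model on the line.* Let $G'\subset G$ be the union of $\operatorname{supp}\mu_G$ and all its translates by the $\gamma_x$. This finite set contains $0$, all the $\gamma_x$, and the supports of $Au$ and $A_0u$. Choose a homomorphism $\theta:G\to\mathbb Z$ that is injective on $G'$. Let $B_0$ be a bounded interval containing the supports of $\tilde g$, $g_i$ and $g_i^*$.

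Choose an integer $N>1/\varepsilon$ such that the intervals $B_0+N\theta(\gamma)$, $\gamma\in G'$, are disjoint, and
$$D^\circ=\bigcup_{\gamma\in G'\setminus\{0\}}(B_0+N\theta(\gamma))$$
misses $E$. Since $E$ is thin, this excludes only a set of integers $N$ of density zero.

On $\ell^p(G';L^p(B_0))$ define the isometry
$$\mathcal I_0F=\sum_{\gamma\in G'}T_{N\theta(\gamma)}F(\gamma).$$
Define the contraction $\mathcal J_0:L^p\to\ell^p(G;L^p)$ by $(\mathcal J_0f)(\gamma)=1_{B_0}T_{-N\theta(\gamma)}f$ for $\gamma\in G'\setminus\{0\}$, and by zero elsewhere. Since $(A_0u)(0)=0$, the function $\mathcal I_0A_0u$ is supported in $D^\circ$, and $\mathcal J_0\mathcal I_0A_0=A_0$.

Put $g''=\mathcal I_0(\mu_G\otimes\tilde g)\ge0$. Then $\|g''-\tilde g\|_{\mathcal X}<\varepsilon/4$. For $x=(s,j,i)$, the translate of $g''$ by $N\theta(\gamma_x)+\tau_i$ is exactly $\mathcal I_0A\delta_x$. By continuity of translation, we can choose rationally independent numbers $\lambda_x$ so close to these translations that
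$$|\lambda_x-N\theta(\gamma_x)|<\varepsilon,\qquad\|T_{\lambda_x}g''-\mathcal I_0A\delta_x\|_{\mathcal X}\le\frac{\varepsilon}{4C''}.$$
The integers $\theta(\gamma_x)$ are distinct and nonzero, as required.

*Adding the stabilizer.* Apply Lemma 8 with $\delta=\varepsilon/(4C'')$, translating the construction so that $D'$ misses the thin set $E\cup D^\circ$. Take $\phi$ from Section 4 and set
$$g'=g''+\psi,\qquad D=D^\circ\cup D',$$
$$\Psi u=\mathcal I_0A_0u^{\rm lo}+\mathcal ISu,\qquad Qf=\Psi\mathcal L(\mathcal J_0f,\mathcal Jf).$$
Then $g'\ge0$ and $\|g'-g\|_{\mathcal X}<\varepsilon$.

By Lemma 4(iii), (4.8) and (5.4), we have $\|\Psi u\|_p\le C[u]$. Since $D^\circ$ and $D'$ are disjoint, Lemma 7 gives
$$\mathcal L(\mathcal J_0\Psi u,\mathcal J\Psi u)=\mathcal L(A_0u^{\rm lo},Su)=u-\phi(u)\alpha .$$
It follows that $[u]\le C\|\Psi u\|_p$ and $Q\Psi=\Psi$. Thus $\|\cdot\|_*$ and $\|\cdot\|_B$ are equivalent, with constants depending only on $\kappa$, and $\ker\Psi=\mathbb R\alpha$.

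Now (a) follows from $\phi(\alpha)=1$ and the bound involving $C''$. Part (b) follows from Lemma 5. Part (c) follows from $Q\Psi=\Psi$ and the estimate in Lemma 7.

For (d), the choice of the $\lambda_x$ and of $\psi$ gives
$$\Big\|\sum_xu_xT_{\lambda_x}g'-\mathcal I_0Au-\mathcal ISu\Big\|_p\le\frac\varepsilon2\|u\|_B .$$
Lemma 6 and $\|h-h_0\|_{\mathcal X}<\varepsilon/4$ then yield
$$\Big\|\sum_xu_xT_{\lambda_x}g'-\phi(u)h-\Psi u\Big\|_p\le\varepsilon\|u\|_B\le C\varepsilon\|u\|_* .$$
Running the construction with $\varepsilon/C$ in place of $\varepsilon$ proves (d). This completes the proofs of Proposition 3 and Theorem 1. ∎

## 7. Proof of Theorem 2

Normalize $\|g\|_p=1$. Let $c_n(f)$ be the coefficients of $f$ in the basis, and let $K$ be the basis constant. We first use the compactness argument of [OSSZ], which also appears in [LT1].

**Claim.** *If $1<r\le p$ and $g\in L^r$, then $f\mapsto(c_n(f))$ is not bounded from $L^p$ to $\ell^{r'}$.*

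The basis vectors are uniformly separated, so $\{\lambda_n\}$ is uniformly discrete. Hence $\sum_n\|T_{\lambda_n}g\|^r_{L^r[0,1]}<\infty$. By Hölder's inequality,
$$\Big\|f-\sum_{n\le N}c_n(f)T_{\lambda_n}g\Big\|_{L^r[0,1]}\le\|(c_n(f))\|_{r'}\Big(\sum_{n>N}\|T_{\lambda_n}g\|_{L^r[0,1]}^r\Big)^{1/r}.$$
If the coefficient map were bounded, the restriction operator $L^p(\mathbb R)\to L^r[0,1]$ would be a norm limit of finite rank operators. The Rademacher functions show that it is not compact. This proves the claim.

(a) By the theorem of Gurariĭ–Gurariĭ [GG] and James [J], the coefficient map of a normalized basis of a uniformly convex space is bounded into $\ell^q$ for some $1<q<\infty$. The claim gives $g\notin L^r$ for $1<r\le\min(p,q')$. Since $g\in L^p$, it follows that $g\notin L^1$ as well.

(b) For $1<p\le2$ we have the inequality [BCL]
$$\|f\|_p^2+(p-1)\|h\|_p^2\le\tfrac12\big(\|f+h\|_p^2+\|f-h\|_p^2\big).$$
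Let $x,y$ be successive finite blocks of the basis. Apply the inequality with $f=x+y/2$ and $h=y/2$, and use $\|x\|_p\le K\|x+y/2\|_p$. This gives
$$\|x+y\|_p^2\ge(2K^{-2}-1)\|x\|_p^2+\tfrac{p-1}2\|y\|_p^2 .\tag{7.1}$$

Fix $q$ with $2<q<p'$, and an integer $m\ge2$ with $(p-1)m/4\ge m^{2/q}$. Define $K_p\in(1,\sqrt2)$ by $(2K_p^{-2}-1)^m=1/2$. Suppose that $K<K_p$. Iterating (7.1), any $m$ successive blocks satisfy
$$\|x_1+\dots+x_m\|_p^2\ge\frac{p-1}4\sum_i\|x_i\|_p^2\ge m^{2/q}\min_i\|x_i\|_p^2 .$$
By induction on $j\geq 0$, a finite combination with at least $m^j$ coefficients of modulus at least $s$ has norm at least $m^{j/q}s/(2K)$. The coefficient map is therefore bounded into weak $\ell^q$, and hence into $\ell^{p'}$. This contradicts the claim with $r=p$. ∎

## 8. Remarks

1. The existence statement in Theorem 1 extends to $L^p(\mathbb R^d)$. Products of basis functions are translates of $g\otimes g$. In the usual square ordering they form a basis of $L^p(\mathbb R^2)$, because each partial sum projection is a sum of at most three tensor products of projections onto intervals of indices. Now iterate.

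2. Our translations are not listed by increasing modulus. The frames in [LT3] satisfy $|\lambda_n|=n+o(1)$. Whether that ordering is possible for $p\le(1+\sqrt5)/2$ is not decided here.
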